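\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\kk}{{\bar k}}

\begin{document}
\title[Global vanishing viscosity limit]{Uniform Pointwise Estimates and the Global Vanishing Viscosity Limit for the Multidimensional Navier--Stokes Equations with Degenerate Viscosities and Large Spherically Symmetric Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid limit of the barotropic Navier--Stokes equations in $\R^2$ and $\R^3$ beyond the formation of shocks and implosions. The viscosities obey the Bresch--Desjardins relation and are proportional to the pressure. We show that spherically symmetric flows then solve the Euler equations exactly, with the material derivative replaced by a nonlocal derivative of order one half. This gives a maximum principle for the Riemann invariants. For large finite-mass data, with $\gamma>1$ in $\R^2$ and $1<\gamma<3$ in $\R^3$, we construct a unique global smooth solution. Its sound speed and effective velocity are bounded by $C/\sqrt m$, where $m$ is the enclosed mass and $C$ is independent of time and of the viscosity. As the viscosity vanishes, a subsequence converges strongly in the energy norm, on every finite time interval and up to the origin, to a weak solution of the Euler equations. The limit satisfies every convex weak entropy inequality wherever the enclosed mass is positive. Its incoming Riemann invariant grows at most like $|x|^{-k}$, with an explicit exponent $k$ which, for $\gamma\le5/3$ in $\R^3$, is the limiting exponent of the known smooth implosions.
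\end{abstract}
\maketitle

\section{Introduction}
A viscous barotropic gas in $\R^d$, $d\ge2$, with density $\rho$ and velocity $\mathbf u$ is described by the compressible Navier--Stokes equations (\textbf{CNS})
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho\mathbf u)=0,\\[1mm]
(\rho\mathbf u)_t+\dv(\rho\mathbf u\otimes\mathbf u)+\nabla P
=\ep\dv\big(\mu(\rho)(\nabla\mathbf u+\nabla\mathbf u^\top)+\lambda(\rho)\dv\mathbf u\,\mathbb I_d\big),
\end{cases}
\end{equation}
where $\ep\in(0,1]$ and $P=\rho^\gamma/\gamma$ with $\gamma>1$. Among the degenerate laws $(\mu,\lambda)=(\alpha,\beta)\rho^\delta$ we consider
\begin{equation}\label{visc}
\mu=\tfrac12P,\qquad \lambda=(\gamma-1)P .
\end{equation}
Thus $\delta=\gamma$, both coefficients are positive, and the Bresch--Desjardins (BD) relation $\lambda=2(\rho\mu'-\mu)$ of \cite{BD} holds. Setting $\ep=0$ gives the Euler equations
\begin{equation}\label{euler}
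\rho_t+\dv(\rho\mathbf u)=0,\qquad (\rho\mathbf u)_t+\dv(\rho\mathbf u\otimes\mathbf u)+\nabla P=0 .
\end{equation}

For $0<\delta<1$, Chen--Chen--Zhu \cite{CCZ} proved that regular solutions of \eqref{ns} with far-field vacuum converge to regular solutions of \eqref{euler} on a short time interval. They named as a further goal the inviscid limit for multidimensional entropy weak solutions in the whole space. We treat that problem for the law \eqref{visc} and large spherically symmetric data of finite mass.

\subsection{Global regularity and implosion}
Smooth spherically symmetric solutions of \eqref{euler} can implode \cite{MRRS,BCG}, and small powers $\delta$ do not prevent this in \eqref{ns} \cite{CLZ}. For BD viscosities, large symmetric solutions in $\R^3$ or in a ball are known to stay regular in parts of the range $\gamma\le6\delta-3$. See Chen--Zhang--Zhu \cite{CZZ} and Huang--Meng \cite{HM} for $\delta\le1$. For $\delta>1$, Huang--Li \cite{HL} and Fan--Huang--Lei \cite{FHL} require in addition $\gamma\ge2\delta-1$, which excludes \eqref{visc}. These results concern a fixed viscosity.

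\subsection{Vanishing viscosity limit}
With artificial viscosity, the Riemann invariants of the one-dimensional isentropic system satisfy a maximum principle \cite{CCS}. This is the starting point of the $L^\infty$ theory of entropy solutions \cite{DP,Chen,LPT,LPS}. With physical viscosity that argument fails. Chen--Perepelitsa \cite{CP} therefore replaced the pointwise bounds by energy estimates, and Chen--Kang--Vasseur \cite{CKV} treated small BV solutions by relative entropy.

The closest work in several dimensions is that of Chen--Wang \cite{CW}. They obtained finite relative-energy solutions of \eqref{euler} with spherical symmetry as limits of \textbf{CNS} with degenerate viscosities; see \cite{CP2,Sch} for artificial viscosity. The estimates in these papers are integral estimates. Global limits towards smooth expanding flows are studied in \cite{HXY,BZZ}. For the inviscid system, weighted Riemann invariants were used by Tsuge \cite{Ts} in nozzles, and by Huang--Li--Yuan \cite{HLY} for exterior or outgoing symmetric flows. The constant $(1+\sqrt{2/(\gamma-1)})^2$ below already occurs in \cite{Ts}.

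We have not found in the literature a pointwise bound for large multidimensional solutions of \eqref{ns} that is uniform in $\ep$ and survives shock formation and focusing. We obtain such bounds from three observations.
\begin{enumerate}
\item[(i)] Let $r(t,y)$ be the radius of the particle with mass coordinate $y$, and write the Euler equations as $r_{tt}=\mathcal F[r]$. Under \eqref{visc}, \textbf{CNS} reads $r_{tt}=(1+\ep\partial_t)\mathcal F[r]$, which is Rayleigh's stiffness-proportional damping. Hence
\[
\D^2r=\mathcal F[r],\qquad \D=\partial_t(1+\ep\partial_t)^{-1/2}.
\]
The operator $\D$ has a positive difference kernel. It therefore satisfies a maximum principle and the convexity inequality of C\'ordoba--C\'ordoba \cite{CC}. Since the sound speed is a convex function of $(r,r_y)$, as in McCann's displacement convexity \cite{Mc}, the Riemann invariants built from the velocity $\D r$ are subsolutions of their inviscid equations.
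\item[(ii)] A power of $r$ turns the geometric source, which is singular at the origin, into an outward force. This controls the incoming invariant.
\item[(iii)] The energy lying outside a particle is a strict subsolution of the equation for the outgoing invariant. This converts the energy bound into a pointwise bound.
\end{enumerate}

The results are stated in \S2, and the nonlocal formulation is derived in \S3. In \S4 we construct approximate solutions and estimate them uniformly. The two theorems are proved in \S5 and \S6. The appendix collects the properties of $\D$ and the compactness theorem that we use.

\section{Main Theorems}
We write $r=|x|$ and $\mathbf u=u(t,r)x/r$, and similarly for other radial vector fields. Put
\[
n=d-1,\quad \theta=\frac{\gamma-1}2,\quad \ell=\frac1\theta,\quad c=\rho^\theta,\quad h=\frac{c^2}{\gamma-1},\quad e=\frac h\gamma .
\]
Here $c$ is the sound speed, $h$ the enthalpy and $e$ the specific internal energy. The enclosed mass and the BD effective velocity are
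\[
m(t,r)=\int_0^r\rho(t,s)s^n\dd s,\qquad v=u+\ep h_r .
\]
We assume throughout that
\begin{equation}\label{range}
\gamma>1,\qquad (d-2)\gamma<d .
\end{equation}
This allows every $\gamma>1$ in $\R^2$ and $1<\gamma<3$ in $\R^3$. It gives
\[
k:=\frac{n}{(1+\sqrt\ell)^2}\;<\;\kk:=\frac n{1+\ell}\;<\;1 .
\]

Let $M>0$ be arbitrary. We consider smooth spherically symmetric data on $\R^d$, with the total mass normalized, such that
\begin{equation}\label{data}
\begin{gathered}
\rho_0>0,\qquad \int_0^\infty\rho_0r^n\dd r=1,\\
(1+r)^{\kk}\big(c_0+|v_0|\big)\le M,\qquad \ep\big(|\partial_ru_0|+|\partial_rv_0|\big)\le\tfrac14 .
\end{gathered}
\end{equation}
The density may decay arbitrarily fast in the far field.

\begin{definition}\label{def}
A global regular solution is a spherically symmetric solution $(\rho,\mathbf u)\in C^\infty([0,\infty)\times\R^d)$ of \eqref{ns}--\eqref{visc} such that $\rho>0$, the total mass is conserved, and, for every $T>0$,
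\[
\sqrt\rho\,v\in L^\infty(0,T;L^2(\R^d)),\qquad \sqrt\rho\,(u-v)\in L^2((0,T)\times\R^d).
\]
\end{definition}

\begin{theorem}[Existence and Uniform Estimates]\label{th1}
Let \eqref{range} and \eqref{data} hold, with $\ep\in(0,1]$. Then \eqref{ns}--\eqref{visc} has a unique global regular solution with data $(\rho_0,u_0)$. There is $C=C(d,\gamma,M)$, independent of $\ep$ and $t$, such that for all $t\ge0$ and $r>0$,
\begin{equation}\label{main1}
c+|v|\le\frac{C}{\sqrt{m(t,r)}},\qquad v\ge-Cr^{-\kk},\qquad c\le C\ep^{-\kk/(1+\kk)} .
\end{equation}
The velocity $w$ defined in \eqref{defw}, which is an average of $u$ along the particle path, satisfies
\begin{equation}\label{main2}
|w|\le\frac C{\sqrt{m(t,r)}},\qquad \ell c-w\le Cr^{-\kk},
\end{equation}
\begin{equation}\label{main3}
\int_0^\infty\!\!\int_0^\infty\rho\big(|u-v|^2+|w-v|^2\big)r^n\dd r\dd t\le C\ep .
\end{equation}
Moreover, for each $y_0\in(0,1)$ there is $N=N(d,\gamma,M,y_0)$ such that
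\begin{equation}\label{main4}
\ell c-w\le Cr^{-k}+\ep e^{Nt}\qquad\text{wherever } m(t,r)\ge y_0 .
\end{equation}
\end{theorem}

Let $\pi$ be the probability measure on $(-1,1)$ with density proportional to $(1-s^2)^{(\ell-1)/2}$. The weak entropy pairs are \cite{LPT}
\begin{equation}\label{pairs}
\begin{split}
\eta^\psi(\rho,u)&=\rho\int\psi(u+\ell cs)\dd\pi(s),\\
q^\psi(\rho,u)&=\rho\int(u+cs)\psi(u+\ell cs)\dd\pi(s).
\end{split}
\end{equation}

\begin{theorem}[Global Inviscid Limit]\label{th2}
Let \eqref{range} hold. Let $(\rho_0^\ep,u_0^\ep)$ satisfy \eqref{data} with $M$ independent of $\ep$, and suppose that $(\rho_0^\ep,\rho_0^\ep v_0^\ep)\to(\rho_0,\rho_0u_0)$ in $L^1(\R^d)$ as $\ep\to0$. Then, along a subsequence and for every $T>0$, the solutions of Theorem \ref{th1} satisfy
\begin{equation}\label{conv}
\rho^\ep\to\rho\ \text{ in }L^\gamma((0,T)\times\R^d),\qquad
\sqrt{\rho^\ep}\,u^\ep\to\sqrt\rho\,u\ \text{ in }L^2((0,T)\times\R^d).
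\end{equation}
The limit has the following properties.
\begin{enumerate}
\item[\rm(i)] It is a weak solution of \eqref{euler} in $[0,\infty)\times\R^d$, origin included, with data $(\rho_0,\rho_0\mathbf u_0)$. It conserves mass, and for a.e.\ $t$ its energy does not exceed the initial energy.
\item[\rm(ii)] Almost everywhere on $\{\rho>0\}$, with $C=C(d,\gamma,M)$,
\[
c+|u|\le\frac C{\sqrt{m(t,r)}},\qquad \ell c-u\le Cr^{-k}.
\]
\item[\rm(iii)] The set $\Omega=\{(t,r):t>0,\ m(t,r)>0\}$ is open, and $\rho=0$ a.e.\ outside it. For every convex $\psi\in C^2(\R)$, with no growth restriction,
\begin{equation}\label{entropy}
\partial_t\eta^\psi+\partial_rq^\psi+\frac{nu}r\,\rho\,\partial_\rho\eta^\psi\le0\quad\text{in the sense of distributions in }\Omega .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{th2} applies to all measurable symmetric Euler data of unit mass with $(1+r)^{\kk}(c_0+|u_0|)$ bounded. Jumps, vacuum regions and large inward velocities are allowed. Indeed, truncate and mollify the data, add a small Gaussian to the density, and normalize the mass. Each such approximation satisfies \eqref{data} for small $\ep$, with a uniform $M$, and a diagonal argument applies.
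\end{remark}

\begin{remark}
For $d=3$ and $\gamma\le5/3$, the number $1+k$ is the limit of the blow-up speeds of the smooth implosions of \cite{MRRS}; it is denoted by $\Lambda^*(\gamma)$ in \cite{CLZ}. For $\gamma=1+2/d$, consider the classical homogeneous compression
\[
u=-\frac r{2(T-t)},\qquad c=\frac r{2\sqrt d\,(T-t)} .
\]
Along its incoming characteristics, $\ell c-u$ is exactly proportional to $r^{-k}$. Neither fact is used below.
\end{remark}

\begin{remark}
The theorems do not cover the range $\delta<1$ of \cite{CCZ}. For $\delta\ne\gamma$ the relaxation time of $v$ depends on the density, and the analogue of $\D$ no longer commutes with $\partial_y$. The pointwise bounds concern $\rho$, $v$ and $w$; the velocity $u$ is compared with $v$ through \eqref{main3}. We do not prove uniqueness of the limit.
\end{remark}

\section{Reformulation}
\subsection{New variables}
For symmetric flows, the momentum equation is
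\begin{equation}\label{radial}
\rho(u_t+uu_r)+P_r=\ep\Big((\gamma P\dv\mathbf u)_r-\frac{nu}rP_r\Big).
\end{equation}
Let $y=m(t,r)$ be the mass coordinate and $r(t,y)$ the inverse function. From now on $\partial_t$ is taken at fixed $y$, unless we say that Eulerian variables are used. Then
\[
r_t=u,\qquad \rho^{-1}=r^nr_y,\qquad \partial_r=r_y^{-1}\partial_y,\qquad h_r=r^nP_y .
\]
Since $P_t=-\gamma P\dv\mathbf u$, equation \eqref{radial} reads $u_t+h_r+\ep(h_r)_t=0$, that is,
\begin{equation}\label{lag}
v_t=-h_r=\frac{u-v}\ep .
\end{equation}

For a bounded function of $t\in(-\infty,T]$, define
\begin{equation}\label{ID}
\I f(t)=\int_0^\infty G(s)f(t-s)\dd s,\qquad
\D f(t)=\int_0^\infty\kappa(s)\big(f(t)-f(t-s)\big)\dd s,
\end{equation}
where $G(s)=(\pi\ep s)^{-1/2}e^{-s/\ep}$ and $\kappa=-G'>0$. Symbolically, $\I=(1+\ep\partial_t)^{-1/2}$ and $\D=\partial_t\I$. Their properties are listed in Lemma \ref{lemA}.

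These operators need a past. For the particle initially at radius $a$, we set
\begin{equation}\label{past}
r(t)=a-2\ep\big(1-e^{t/\ep}\big)v_0(a)\qquad\text{for }t\le0,
\end{equation}
and we keep the definitions $u=r_t$ and $\rho^{-1}=r^nr_y$ for $t<0$. By \eqref{data}, both $r/a$ and $r_a$ lie in $[\frac12,\frac32]$ there. Hence
\begin{equation}\label{pastbd}
(1+r)^{\kk}\big(c+|u|\big)\le C,\qquad u\le r/\ep\qquad\text{for }t<0 .
\end{equation}
The extension is chosen so that $\I^2u=v_0$ at $t=0$. By \eqref{lag}, $v=\I^2u$ for $t\ge0$, and we use this formula to define $v$ for $t<0$. Finally, put
\begin{equation}\label{defw}
w=\I u=\D r,\qquad \bar r=\I^2r,\qquad H=\ell c,\qquad Z=H-w,\qquad W=H+w .
\end{equation}
Then
\begin{equation}\label{rbar}
v=\I w=\bar r_t=\frac{r-\bar r}\ep,\qquad \D w=v_t=-cH_r\quad\text{for }t>0 .
\end{equation}
The last identity is the inviscid momentum equation with $\partial_t$ replaced by $\D$.

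\subsection{Mathematical structure of the reformulated system}
Let $L_\pm=\D\pm c\,\partial_r$. We also introduce
\[
\xi=\frac{r^{1+\kk}}{1+\kk},\qquad \tilde w=\D\xi,\qquad \tilde H=r^{\kk}H,\qquad \tilde Z=\tilde H-\tilde w .
\]

\begin{lemma}\label{structure}
Consider a smooth solution with $\rho>0$, extended by \eqref{past}. For $t>0$ and $r>0$,
\begin{gather}
\D H+cw_r\le-\frac{ncw}r,\qquad L_+W\le-\frac{ncw}r,\qquad L_-Z\le-\frac{ncw}r,\label{RI}\\
\D\tilde w\ge-r^{\kk}h_r,\qquad L_-\tilde Z<0 .\label{tRI}
\end{gather}
For all $t$,
\begin{equation}\label{compare}
r^{\kk}Z\le\tilde Z,\qquad \I\tilde w\le r^{\kk}v .
\end{equation}
\end{lemma}

\begin{proof}
The function $H=\ell(r^nr_y)^{-\theta}$ is log-convex, hence convex, in $(r,r_y)\in(0,\infty)^2$. Since $\D r=w$ and $\D r_y=w_y$, Lemma \ref{lemA}(iii) gives
\[
\D H\le-\frac{nc}r\,w-\frac c{r_y}\,w_y .
\]
This is the first inequality in \eqref{RI}. Adding and subtracting $\D w=-cH_r$ gives the other two.

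Put $\bar\xi=\I^2\xi$. As $\xi$ is a convex function of $r$,
\begin{equation}\label{jensen}
\tilde w\le r^{\kk}w,\qquad \bar\xi-\xi\ge r^{\kk}(\bar r-r).
\end{equation}
Since $\ep\I\tilde w=\xi-\bar\xi$, this proves \eqref{compare}. By Lemma \ref{lemA}(ii) and $\xi_t=r^{\kk}r_t$,
\[
\ep^2\big(\D^2\xi-r^{\kk}\D^2r\big)=\bar\xi-\xi-r^{\kk}(\bar r-r)\ge0 .
\]
Therefore
\[
\D\tilde w\ge-r^{\kk}cH_r=-c\tilde H_r+\kk r^{\kk-1}cH .
\]
Finally, the relation $n=(1+\ell)\kk$ gives $\tilde H=\ell\,\xi_y^{-\theta}$, a convex function of $\xi_y$ alone. Hence $\D\tilde H\le-c\tilde w_r$. Subtracting the last two inequalities yields $L_-\tilde Z\le-\kk r^{\kk-1}cH<0$.
\end{proof}

\begin{lemma}\label{entlemma}
In the same setting, let $\psi\in C^2(\R)$ be convex and put
\[
\hat\eta(H,w)=\int\psi(w+Hs)\dd\pi,\qquad \hat q(H,w)=\rho c\int s\,\psi(w+Hs)\dd\pi .
\]
Then, for $t>0$,
\begin{equation}\label{entL}
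\D\hat\eta+r^n\hat q_y\le-\frac{ncw}r\,\hat\eta_H .
\end{equation}
For the energy $E=\frac12w^2+e=\frac12w^2+\frac1{2\gamma\ell}H^2$, we have
\begin{equation}\label{enL}
\D E+(r^nPw)_y\le-Q,
\end{equation}
where
\[
Q=\int_0^\infty\kappa(s)\Big(\frac{|w(t)-w(t-s)|^2}2+\frac{|H(t)-H(t-s)|^2}{2\gamma\ell}\Big)\dd s .
\]
\end{lemma}

\begin{proof}
The function $\hat\eta$ is convex in $(H,w)$. It is also even in $H$, so $\hat\eta_H\ge0$ for $H\ge0$. By Lemma \ref{lemA}(iii), \eqref{rbar} and \eqref{RI},
\[
\D\hat\eta\le\hat\eta_H\D H+\hat\eta_w\D w\le-c\,(\hat\eta_Hw_r+\hat\eta_wH_r)-\frac{ncw}r\hat\eta_H .
\]
Clearly $\hat q_w=\rho c\,\hat\eta_H$. Integration by parts in $s$ gives
\[
H\int(1-s^2)\psi'(w+Hs)\dd\pi=(\ell+1)\int s\,\psi(w+Hs)\dd\pi .
\]
Since $\rho c=c^{\ell+1}$, it follows that $\hat q_H=\rho c\,\hat\eta_w$. This proves \eqref{entL}, because $\rho^{-1}\partial_r=r^n\partial_y$.

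For the quadratic function $E$ we have the identity $\D E=w\D w+\frac c\gamma\D H-Q$. Here $w\D w=-r^nP_yw$, and $\frac c\gamma\D H\le-P(r^nw)_y$ by \eqref{RI}. This gives \eqref{enL}.
\end{proof}

\section{Uniform Estimates for the Reformulated Problem}
Below, $C$ depends only on $(d,\gamma,M)$ unless another dependence is indicated. We set $\Lambda=2/\ep$.

\subsection{Construction of the approximate solutions}
Since $\rho_0\to0$ at infinity, there are radii $b\to\infty$ with $\rho_0(b)=\min_{[0,b]}\rho_0$. For such $b$, we keep only the particles with initial radius $a\le b$, that is, $0\le y\le y_b:=m(0,b)$. On the outermost particle we prescribe
\begin{equation}\label{bc}
\rho(t,y_b)=\rho_b(t):=\rho_0(b)e^{-d\Lambda t}.
\end{equation}
Equivalently, $\dv\mathbf u=d\Lambda$ at $y=y_b$.

\begin{lemma}\label{approx}
This problem has a global solution with $\rho>0$. It is smooth for $y<y_b$, including the center, and classical up to $y=y_b$. It satisfies
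\begin{equation}\label{rough}
u\le\Lambda r,\qquad \rho\ge\rho_b(t),\qquad \ep h_r\ge-\bar r/\ep-\Lambda r .
\end{equation}
For $y_1<1$ and $T>0$, the density has a positive lower bound on $[0,T]\times[0,y_1]$ that is independent of large $b$.
\end{lemma}

\begin{proof}
We divide the proof into four steps.

1. \emph{Local existence and continuation.} Use the label $a$, and put
\[
\phi=\frac ra,\qquad \bar\phi=\frac{\bar r}a,\qquad \Phi=\phi^d,\qquad J=\frac{\rho_0}\rho=\Phi+\frac ad\,\Phi_a .
\]
Let $\Delta_{d+2}=\partial_a^2+\frac{d+1}a\partial_a$ be the radial Laplacian of $\R^{d+2}$, so that $a\Delta_{d+2}\Phi=dJ_a$. The equations $r_t=v-\ep h_r$ and $\bar r_t=v=(r-\bar r)/\ep$ become
\begin{equation}\label{Phi}
\Phi_t=D\Delta_{d+2}\Phi+f,\qquad \ep\bar\phi_t=\phi-\bar\phi,
\end{equation}
where
\[
D=\frac{\ep c^2\phi^{2n}}{J^2},\qquad f=\frac d\ep\,\phi^n(\phi-\bar\phi)-dDJ\,\frac{(\log\rho_0)_a}a .
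\]
The data are $\Phi=1$ and $\bar\phi=1-\ep v_0/a$. Condition \eqref{bc} is the linear Robin condition $J(t,b)=e^{d\Lambda t}$, which is compatible with the data.

Thus \eqref{Phi} is a scalar quasilinear parabolic equation on a ball of $\R^{d+2}$, coupled to an ordinary differential equation. The Schauder theory \cite{LSU} and a contraction argument give a local radial solution $\Phi\in C^{1+\nu/2,2+\nu}$ for some $\nu\in(0,1)$. Difference quotients show that it is smooth for $a<b$, and that $\Phi_t$ is of class $C^{1+\nu/2,2+\nu}$ up to $a=b$ for $t>0$.

Regarded as a radial function on $\R^d$, with variable $z$ and $|z|=a$, the function $J$ solves
\begin{equation}\label{J}
J_t=\dv_z\big(D\nabla_zJ+zf/d\big),\qquad\text{and}\qquad\Phi(t,a)=d\int_0^1J(t,sa)s^n\dd s .
\end{equation}
Suppose that $J$ stays between positive constants. Then so do $\Phi$ and $D$, and $f$ is bounded. The De Giorgi--Nash estimate \cite{LSU} makes $J$ H\"older continuous, and hence also $\Phi$, $D$ and $f$. The Schauder estimate for \eqref{Phi} then continues the solution. It therefore suffices to bound $\rho$ from above and below.

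2. \emph{Upper bound of $u/r$.} Initially $\bar r_a=1-\ep v_0'>0$. Since $\ep\bar r_t=r-\bar r$, both $\bar r$ and $\bar r_a$ stay positive for $a>0$. By \eqref{rbar},
\begin{equation}\label{divv}
v/r\le1/\ep,\qquad v_r\le1/\ep,\qquad \dv\mathbf v\le d/\ep .
\end{equation}
By \eqref{radial}, the function $\omega=u/r$ satisfies
\[
\omega_t+\omega^2=\ep c^2\Big(\omega_{rr}+\frac{d+1}r\omega_r\Big)+\Big(\frac vr-\omega\Big)\Big(\gamma r\omega_r+(\gamma d-n)\omega-\frac1\ep\Big).
\]
At an interior maximum with $\omega>\Lambda$, the right-hand side is negative. At a boundary maximum, $d\omega\le\dv\mathbf u=d\Lambda$. Initially $\omega\le\Lambda$. Hence $u\le\Lambda r$, and therefore $r\le ae^{\Lambda t}$ and $\bar r\le2ae^{\Lambda t}$.

The last inequality in \eqref{rough} now follows from $\ep h_r=v-u$ and $v\ge-\bar r/\ep$. Integrating it gives
\begin{equation}\label{hup}
h(t,a)\le h(t,a')+C(\ep,T,a')\qquad\text{for }a\le a'\le b,\ t\le T .
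\end{equation}
Taking $a'=b$ bounds $\rho$ from above.

3. \emph{Lower bound of $\rho$.} At an interior spatial minimum of $\rho$, \eqref{divv} gives $\dv\mathbf u=\dv\mathbf v-\ep\Delta h<d\Lambda$. So $\rho e^{d\Lambda t}$ cannot have a minimum there with $t>0$. By the choice of $b$, we obtain $\rho\ge\rho_b(t)$. The solution is thus global.

4. \emph{Local lower bound.} Let $\zeta(y)\in[0,1]$ be smooth, equal to $1$ on $[0,y_1]$, and supported in $[0,y_2]$ with $y_2<y_b$. Let $\delta_0>0$ be so small that $P>\underline P:=\delta_0e^{-\gamma d\Lambda t}\zeta$ initially. Suppose that $P$ touches $\underline P$ for the first time at some $t\le T$. At the touching point, $P_t\le-\gamma d\Lambda P$, so $\dv\mathbf u\ge d\Lambda$. On the other hand,
\[
\Delta h=\rho r^{2n}P_{yy}+2nr^{n-1}P_y\ge-C(\ep,T,\zeta)\,\delta_0
\]
at that point. If the point is the center, it is a local minimum of $P$, and $\Delta h\ge0$. Hence $\dv\mathbf u\le d/\ep+C(\ep,T,\zeta)\delta_0$. This is a contradiction for $\delta_0$ small, independently of $b$.
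\end{proof}

\subsection{Uniform estimate of the incoming invariant}
\begin{lemma}\label{incoming}
For the approximate solutions, $\tilde Z\le C$ for all $t$ and $y$. Consequently,
\begin{equation}\label{Zbd}
Z\le Cr^{-\kk},\qquad w\ge-Cr^{-\kk},\qquad v\ge-Cr^{-\kk}.
\end{equation}
\end{lemma}

\begin{proof}
For $t\le0$, we have $\tilde H+|\tilde w|\le C$ by \eqref{pastbd}, since $\tilde w=\I(r^{\kk}u)$. At $y=0$, we have $\tilde Z=0$.

Consider next $y=y_b$. Since $\rho\ge\rho_b$, we have $h_r\le0$ there. So $\D\tilde w\ge0$ by \eqref{tRI}, and Lemma \ref{lemA}(iv) gives $\tilde w(t,y_b)\ge-C$. The bound $\rho\ge\rho_b$ also controls the volume:
\begin{equation}\label{vol}
r(t,y_b)^d\le d/\rho_b(t).
\end{equation}
As $\kk/d<\theta$, we get $\tilde H(t,y_b)\le C\rho_b^{\theta-\kk/d}\le C$.

If $\tilde Z$ exceeded these bounds somewhere in $(-\infty,T]\times[0,y_b]$, it would attain its maximum at a point with $t>0$ and $0<y<y_b$. There $\tilde Z_r=0$ and $\D\tilde Z\ge0$, which contradicts \eqref{tRI}. Thus $\tilde Z\le C$. In particular $\tilde w\ge-C$, and \eqref{Zbd} follows from \eqref{compare}.
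\end{proof}

\subsection{Uniform energy estimates}
Fix $T>0$. We write $o_b$ for nonnegative quantities that tend to $0$ as $b\to\infty$, with $\ep$ and $T$ fixed. At $y=y_b$ we have $u\ge v$, since $h_r\le0$. Hence \eqref{Zbd} and \eqref{vol} give
\begin{equation}\label{flux}
-r^nPu\le o_b,\qquad -r^nPw\le o_b\qquad\text{at }y=y_b,
\end{equation}
because both quantities are at most $C\rho_b^\gamma r^{n-\kk}\le C\rho_0(b)^{\gamma-1}$.

Multiply \eqref{lag} by $v$, use $e_t=-P(r^nu)_y$, and integrate. With \eqref{flux}, this gives the BD estimate
\begin{equation}\label{BD}
\int_0^{y_b}\Big(\frac{v^2}2+e\Big)\dd y+\frac1\ep\int_0^t\!\!\int_0^{y_b}|u-v|^2\dd y\dd s\le\int_0^{y_b}\Big(\frac{v_0^2}2+e_0\Big)\dd y+o_b .
\end{equation}

Now let
\[
\E(t,y)=\int_y^{y_b}E(t,y')\dd y'-2\beta_be^t,
\]
where $\beta_b=o_b$ bounds the second quantity in \eqref{flux}. Since $\D e^t\ge\frac12$ for $t\ge0$, integration of \eqref{enL} gives
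\begin{equation}\label{Eout}
\D\E\le r^nPw-\int_y^{y_b}Q\dd y',\qquad \E_y=-E\qquad\text{for }0<t\le T .
\end{equation}
At $y=0$ the flux vanishes, and $\E\le C$ for $t\le0$ by \eqref{pastbd}. We apply Lemma \ref{lemA}(iv) to $\E(\cdot,0)$, and then integrate $\D\E=\partial_t\I\E$ in time. For large $b$ this yields
\begin{equation}\label{energy}
\sup_{t\le T}\int_0^{y_b}E\dd y+\int_0^T\!\!\int_0^{y_b}Q\dd y\dd t\le C .
\end{equation}

By Jensen's inequality, $\int_0^ye\dd y'\ge C^{-1}y^\gamma r^{-d(\gamma-1)}$. Together with \eqref{Zbd} and \eqref{energy}, this gives, for all $t\le T$,
\begin{equation}\label{sigma}
r(t,y)\ge C^{-1}y^{\frac\gamma{d(\gamma-1)}},\qquad Z(t,y)\le Cy^{-\sigma},\qquad\sigma:=\frac{n\gamma}{d(\gamma+1)}<\frac12 .
\end{equation}
The inequality $\sigma<\frac12$ is equivalent to $(d-2)\gamma<d$.

\subsection{Uniform estimate of the outgoing invariant}
\begin{lemma}\label{outgoing}
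For large $b$, we have $H+|w|\le Cy^{-1/2}$ for $t\le T$ and $0<y<y_b$.
\end{lemma}

\begin{proof}
Fix $y_1<y_b$ and put $y_0=y_1/2$. By \eqref{sigma} and \eqref{pastbd}, there is $B=Cy_0^{-\sigma}$ such that $Z\le B$ for $y\ge y_0$, and $W\le B$ for $t\le0$. At a point with $y\ge y_0$ and $W>B$, we have $2w=W-Z>0$. So $L_+W<0$ there by \eqref{RI}. Lemma \ref{lemA}(iii) then gives
\begin{equation}\label{sub1}
L_+\big((y-y_0)(W-B)_+^2\big)\le\frac c{r_y}(W-B)_+^2\qquad\text{for }y\ge y_0 .
\end{equation}
Since $r^nP=\dfrac c{r_y}\cdot\dfrac c\gamma$, it follows from \eqref{Eout} that
\begin{equation}\label{sub2}
L_+\E\le-\frac c{r_y}\Big(\frac{w^2}2-\frac{cw}\gamma+\frac{c^2}{\gamma(\gamma-1)}\Big).
\end{equation}
The quadratic form in parentheses is positive definite, as $\gamma^{-2}<2/(\gamma(\gamma-1))$. So it is at least $2\nu_0(H+|w|)^2$ for some $\nu_0=\nu_0(\gamma)>0$. By \eqref{sub1} and \eqref{sub2},
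\[
\Psi=\E+\nu_0(y-y_0)(W-B)_+^2\qquad\text{satisfies}\qquad L_+\Psi<0\quad\text{for }t>0 .
\]
A maximum of $\Psi$ over $(-\infty,T]\times[y_0,y_1]$ at a point with $t>0$ and $y>y_0$ would give $\D\Psi\ge0$ and $\Psi_r\ge0$, which is impossible. For $t\le0$ and for $y=y_0$, we have $\Psi=\E\le C$. Hence $\Psi\le C$ everywhere. At $y=y_1$ this gives $W\le B+Cy_1^{-1/2}$. The lemma follows because $H+|w|=\max(W,Z)$, $\sigma<\frac12$ and $y_1<1$.
\end{proof}

\subsection{Passing to the limit as $b\to\infty$}
Fix $\ep$, $T$ and $R$. By \eqref{BD}, for each $t\le T$ there is $a'\in[R,R+1]$ at which $h$ is bounded independently of $b$. So \eqref{hup} bounds $\rho$ from above for $a\le R$, and Lemma \ref{approx} bounds it from below.

We can now use the interior estimates for \eqref{J} and \eqref{Phi}, as in Step 1 of Lemma \ref{approx}. They bound all derivatives of $\Phi$ on compact subsets of $[0,\infty)\times\R^{d+2}$, uniformly in $b$. A subsequence therefore converges in $C^\infty_{\rm loc}$ to a smooth solution of \eqref{lag} with $\rho>0$, defined for $t\ge0$ and $0\le y<1$.

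This solution inherits the bounds $u\le\Lambda r$, \eqref{Zbd}, \eqref{sigma} and Lemma \ref{outgoing}. By Fatou's lemma, it also satisfies \eqref{BD} and \eqref{energy} with $y_b=1$ and $o_b=0$. The constants are independent of $T$.

\section{Proof of Theorem \ref{th1}}
We divide the proof into four steps.

1. \emph{Existence and the uniform bounds.} Since $v=\I w$, Lemma \ref{outgoing} gives $|v|\le Cy^{-1/2}$. As $G$ is decreasing,
\[
|v(t)-v(t-s)|\le2\sup_{t'\le t}|w(t')|\int_0^sG\le Cy^{-1/2}\sqrt{s/\ep} .
\]
Using $r=\bar r+\ep v$ and $\bar r_t=v$, we obtain
\begin{equation}\label{incr}
|r(t,y)-r(t-s,y)|\le Cy^{-1/2}\big(s+\sqrt{\ep s}\big)\qquad\text{for }s>0 .
\end{equation}
In particular, $r(t,y)\to\infty$ as $y\to1$. So the gas fills $\R^d$, and we have a global regular solution. The first two bounds in \eqref{main1}, and \eqref{main2}, have already been proved.

From $G\le\ep\kappa$, Jensen's inequality and \eqref{energy},
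\begin{equation}\label{close}
\int_0^\infty\!\!\int_0^1\!\!\int_0^\infty G(s)\big|(H,w)(t,y)-(H,w)(t-s,y)\big|^2\dd s\dd y\dd t\le C\ep .
\end{equation}
Together with $v=\I w$ and \eqref{BD}, this proves \eqref{main3}.

2. \emph{The exponent $k$.} We may assume $y_0<\frac12$. Let $B(r)=C_1r^{-k}$. By \eqref{pastbd}, \eqref{Zbd} and \eqref{sigma}, we can choose $C_1=C_1(d,\gamma,M)$ so that $Z\le B(r)$ for $t\le0$ and for $y\ge\frac12$.

In the rest of this step, $y\in[y_0,\frac12]$ and $C_2$ may depend on $y_0$. There $r$ is bounded below, and $c$ and $w$ are bounded, at all times. By Taylor's formula, \eqref{incr} and Lemma \ref{lemA}(v),
\[
\D B(r)\ge B'(r)w-C_2\int_0^\infty\kappa(s)(s^2+\ep s)\dd s\ge B'(r)w-C_2\ep .
\]
Since $n=k(1+\sqrt\ell)^2$, we have the identity
\[
-ncw+k(\ell c-w)(w-c)=-k\big(w+\sqrt\ell\,c\big)^2 .
\]
Therefore \eqref{RI} yields
\[
L_-(Z-B)\le-\frac kr\big(w+\sqrt\ell\,c\big)^2-\frac kr(Z-B)(w-c)+C_2\ep\le C_2\big(|Z-B|+\ep\big).
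\]
Choose $N$ with $N/\sqrt{1+N}>2C_2$. Suppose that $Z-B-\ep e^{Nt}$ reaches zero for the first time. This happens at some $t>0$ and $y\in[y_0,\frac12)$. At that point its $r$-derivative is nonpositive and its $\D$-derivative is nonnegative. Hence
\[
\frac N{\sqrt{1+\ep N}}\,\ep e^{Nt}\le L_-(Z-B)\le2C_2\ep e^{Nt},
\]
a contradiction. This proves \eqref{main4}.

3. \emph{The density at the center.} The bound $u\le\Lambda r$ holds at all times, so $r(t)-r(t-s)\le\Lambda s\,r(t)$. Hence $w\le\Lambda r$, and $H\le\Lambda r+Cr^{-\kk}$. At the radius $R=\ep^{1/(1+\kk)}$, this gives $H\le CR^{-\kk}$. Integrating
\[
\ep h_r=v-u\ge-Cr^{-\kk}-\Lambda r
\]
over $[r,R]$, and using $\kk<1$, we find $H\le CR^{-\kk}$ for all $r\le R$.

Consider the maximum of $W$ over $(-\infty,T]\times[0,\frac12]$. If it is attained at $y=0$, then $W=H$ there. If it is attained at a point with $t>0$ and $y>0$, then $w\le0$ by \eqref{RI}, so $W\le H\le Z$ there. In either case $W\le CR^{-\kk}$: for $r\le R$ we use the bound on $H$, and for $r\ge R$ we use \eqref{Zbd}. For $t\le0$ and for $y\ge\frac12$, we already know that $W\le C$. Thus $2H=W+Z\le CR^{-\kk}$ also for $r\ge R$. This is the last bound in \eqref{main1}.

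4. \emph{Uniqueness.} Consider two regular solutions with the same data, written in mass coordinates, and let $[f]$ denote the difference of a quantity $f$ between them. By Definition \ref{def}, $[r]\in H^1(0,T;L^2(0,1))$, and $h_r\in L^2((0,T)\times(0,1))$ for each solution.

The function $F(r,r_y)=e$ is log-convex in $(r,r_y)$. It satisfies $F_{r_y}=-r^nP$ and $h_r=F_r-(F_{r_y})_y$. Integration by parts and convexity give
\[
\int_0^Y[h_r][r]\dd y\ge[r^nP][r]\big|_{y=Y}.
\]
Since the mass is finite, $\liminf_{y\to1}P=0$. Hence, for a.e.\ $t$ and each solution,
\[
r^nP(Y)\le\int_Y^1|h_r|\dd y\le(1-Y)^{1/2}\|h_r\|_{L^2}.
\]
Also $(1-Y)^{1/2}[r]\to0$ along a sequence $Y\to1$, because $[r]\in L^2$. Therefore $\int_0^1[h_r][r]\dd y\ge0$. From $r_t=v-\ep h_r$ and $v_t=(r_t-v)/\ep$, we get, with $\bar r=r-\ep v$,
\[
\frac{\rm d}{{\rm d}t}\big(\|[r]\|_{L^2}^2+\|[\bar r]\|_{L^2}^2\big)\le\frac2\ep\big(\|[r]\|_{L^2}^2+\|[\bar r]\|_{L^2}^2\big).
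\]
The two solutions therefore coincide. \qed

\section{Vanishing Viscosity Limit as $\ep\to0$}
We prove Theorem \ref{th2} in four steps, passing to subsequences without relabeling. Derivatives are Eulerian in this section.

1. \emph{The mass function.} By \eqref{BD}, $\rho^\ep$ is bounded in $L^\infty(0,T;L^\gamma(\R^d))$. So $m^\ep$ is equicontinuous in $r$. Moreover, $\partial_tm^\ep=-r^n\rho^\ep u^\ep$ is bounded in $L^2(0,T;L^1(0,\infty))$. Thus local averages of $m^\ep$ in $r$ are equicontinuous in $t$, and hence so is $m^\ep$ itself. It follows that $m^\ep\to m$ locally uniformly, where $m$ is the mass function of the weak limit $\rho$ of $\rho^\ep$. In particular $\Omega$ is open, and $\rho=0$ a.e.\ outside $\Omega$.

By \eqref{incr} and the $L^1$ convergence of $\rho_0^\ep$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \limsup_{\ep\to0}\ \sup_{t\le T}\big(1-m^\ep(t,R)\big)=0 .
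\end{equation}

2. \emph{Compactness in $\Omega$.} Let $O\Subset\Omega$ be open. For small $\ep$, we have $m^\ep\ge y_0>0$ on $O$. So $(H^\ep,w^\ep)$ is bounded on $O$, and along the whole past of every particle that meets $O$.

Let $\psi$ be convex, and evaluate $\eta=\eta^\psi$ and $q=q^\psi$ at $(\rho^\ep,w^\ep)$. Then $\eta=\rho\hat\eta$ and $q=\rho w\hat\eta+\hat q$. We multiply \eqref{entL} by $\rho r^n$ and use the continuity equation. Omitting the superscript $\ep$, we obtain
\begin{equation}\label{entE}
\eta_t+q_r+\frac{nw}r\,\rho\,\partial_\rho\eta\le r^{-n}\Big(\partial_t\big(r^n\rho(\hat\eta-\I\hat\eta)\big)+\partial_r\big(r^n\rho(w\hat\eta-u\,\I\hat\eta)\big)\Big).
\end{equation}
The function $\hat\eta$ is Lipschitz on bounded sets. By \eqref{close} and \eqref{main3}, the two quantities differentiated on the right are $O(\sqrt\ep)$ in $L^2(O)$. So the right-hand side tends to zero in $H^{-1}(O)$.

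The difference between the two sides of \eqref{entE} has a sign and is bounded in $H^{-1}(O)$. Hence it is bounded in $L^1_{\rm loc}(O)$. Since $\eta_t+q_r$ is bounded in $W^{-1,\infty}(O)$, Murat's lemma \cite{Mu} shows that it is relatively compact in $H^{-1}_{\rm loc}(O)$. Every $\psi\in C^2(\R)$ is a difference of two convex $C^2$ functions, so this holds for all such $\psi$.

Lemma \ref{lemB} and a diagonal argument now give $(\rho^\ep,\rho^\ep w^\ep)\to(\rho,\rho u)$ a.e.\ in $\Omega$, where we set $u=0$ on $\{\rho=0\}$. As $w^\ep$ is locally bounded, we also have $\sqrt{\rho^\ep}\,w^\ep\to\sqrt\rho\,u$ a.e.\ in $\Omega$. Passing to the limit in \eqref{entE} proves (iii). Passing to the limit in \eqref{main1}, \eqref{main2} and \eqref{main4} proves (ii).

3. \emph{No concentration of energy.} Let $y\le\frac12$. By \eqref{sigma}, we have $H\le w+Cy^{-\sigma}$, and therefore $H+|w|\le2w+Cy^{-\sigma}$. Along the particle path,
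\[
\int_0^Tw\dd t=\I r(T)-\I r(0)\le C_T .
\]
Here we used $r(t,y)\le r(t,\frac12)$, which is bounded for $t\le T$ uniformly in small $\ep$, by \eqref{past} and \eqref{tight}. Thus $\int_0^T(H+|w|)\dd t\le C_Ty^{-\sigma}$. Combining this with Lemma \ref{outgoing}, we obtain
\begin{equation}\label{noconc}
\int_0^T\!\!\int_0^{y_0}(H+|w|)^2\dd y\dd t\le C_T\int_0^{y_0}y^{-\frac12-\sigma}\dd y\le C_T\,y_0^{\frac12-\sigma}
\end{equation}
for $y_0\le\frac12$.

4. \emph{Conclusion.} Split $(0,T)\times\R^d$ into three parts.
\begin{itemize}
\item On $\{m\ge y_0,\ r\le R\}$, the functions $\rho^\ep$ and $\sqrt{\rho^\ep}\,w^\ep$ are bounded and converge a.e.
\item On $\{m<y_0,\ r\le R\}$, we have $m^\ep<2y_0$ for small $\ep$. So the energy there is small by \eqref{noconc}.
\item On $\{r>R\}$, the mass is small by \eqref{tight}, and $c^\ep$ and $w^\ep$ are bounded.
\end{itemize}
Hence $\rho^\ep\to\rho$ in $L^\gamma$ and $\sqrt{\rho^\ep}\,w^\ep\to\sqrt\rho\,u$ in $L^2$. By \eqref{main3}, the second limit also holds with $w^\ep$ replaced by $u^\ep$ or $v^\ep$. This proves \eqref{conv}.

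By \eqref{lag}, the smooth solutions satisfy, in all of $\R^d$,
\[
\rho^\ep_t+\dv(\rho^\ep\mathbf u^\ep)=0,\qquad
(\rho^\ep\mathbf v^\ep)_t+\dv(\rho^\ep\mathbf v^\ep\otimes\mathbf u^\ep)+\nabla P(\rho^\ep)=0 .
\]
All the terms converge, and so do the initial data. This gives \eqref{euler} in the weak sense. Mass is conserved by \eqref{tight}. Finally, the initial energies converge, since $(\rho_0^\ep,v_0^\ep)$ is bounded and $(\rho_0^\ep,\rho_0^\ep v_0^\ep)$ converges in $L^1$. The energy inequality therefore follows from \eqref{BD}. This proves (i). \qed

\appendix
\section{Some Basic Lemmas}

\begin{lemma}\label{lemA}
Let $f$ be bounded and continuous on $(-\infty,T]$. Whenever $\D f(t)$ is written, assume that $f$ is H\"older continuous near $t$ with an exponent larger than $\frac12$.
\begin{enumerate}
\item[\rm(i)] $\int_0^\infty G=1$ and $(G*G)(s)=\ep^{-1}e^{-s/\ep}$. Hence $\ep\,\partial_t\I^2f=f-\I^2f$.
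\item[\rm(ii)] $\D f=\partial_t\I f$. If $f$ is Lipschitz, then $\D f=\I f_t$. If in addition $f_t$ is H\"older continuous near $t$, then
\[
\ep^2\D^2f=\ep f_t-f+\I^2f .
\]
\item[\rm(iii)] If $f$ is vector-valued and $F$ is convex and $C^1$, then $\D F(f)\le\nabla F(f)\cdot\D f$.
\item[\rm(iv)] If $f(t)=\sup_{s\le t}f(s)$, then $\D f(t)\ge0$, with strict inequality unless $f$ is constant on $(-\infty,t]$. In particular, $\D f\le0$ on $(0,T]$ implies $f\le\sup_{s\le0}f(s)$.
\item[\rm(v)] $G\le\ep\kappa$, $\int_0^\infty s\kappa=1$, $\int_0^\infty s^2\kappa=\ep$, and $\D e^{Nt}=N(1+\ep N)^{-1/2}e^{Nt}$ for $N>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Laplace transform of $G$ is $(1+\ep z)^{-1/2}$, and $\kappa(s)=\big(\frac1\ep+\frac1{2s}\big)G(s)$. This gives (i), and (v) after integration by parts.

The first formula in (ii) is Marchaud's formula. For smooth $f$ it is an integration by parts, and the general case follows by mollification. The last formula in (ii) follows from $\D^2f=\partial_t^2\I^2f$ and (i).

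For (iii), integrate
\[
F(f(t))-F(f(t-s))\le\nabla F(f(t))\cdot\big(f(t)-f(t-s)\big)
\]
against $\kappa$, as in \cite{CC}. Statement (iv) follows from $\kappa>0$.
\end{proof}

The last lemma is the compensated compactness theorem for isentropic gas dynamics, valid for every $\gamma>1$.

\begin{lemma}[\cite{DP,Chen,LPT,LPS}]\label{lemB}
Let $O\subset\R^2$ be open, and let $(\rho^\ep,w^\ep)$ be bounded in $L^\infty(O)$ with $\rho^\ep\ge0$. Suppose that
\[
\partial_t\eta^\psi(\rho^\ep,w^\ep)+\partial_rq^\psi(\rho^\ep,w^\ep)
\]
is relatively compact in $H^{-1}_{\rm loc}(O)$ for every $\psi\in C^2(\R)$. Then a subsequence of $(\rho^\ep,\rho^\ep w^\ep)$ converges a.e.\ in $O$.
\end{lemma}

\end{document}
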